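\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}{Corollary}[subsection]
\newtheorem{defn}{Definition}[subsection]
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Mean Square Growth of Matrix Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be an irreducible unitary representation of a semisimple group over a local field. We show that the integral of the square of a matrix coefficient of $\pi$ over a ball of radius $r$ has exact order $e^{2\kappa r}r^d$. The two vectors may be arbitrary nonzero vectors of the Hilbert space, and the upper bound is uniform in them. For tempered $\pi$, this proves the asymptotic Schur orthogonality relations conjectured by Kazhdan and Yom Din. For general $\pi$, it answers a question of theirs. We pass from the tempered case to the general case by twisted integrals, analogous to those which He uses to control theta lifts.
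\end{abstract}

\section{Introduction}

A basic problem in harmonic analysis is to describe the matrix coefficients of an irreducible unitary representation $\pi$ at infinity. Let $G$ be a semisimple group over a local field. For $K$-finite vectors, one has the asymptotic expansions of Harish-Chandra and Casselman. Arbitrary vectors have no such expansions, and their matrix coefficients may tend to zero very slowly. One therefore takes averages. Fix a norm on the Lie algebra and put
$$G_{<r}=\{g \mid \log\max(\|{\rm Ad}\, g\|,\|{\rm Ad}\, g^{-1}\|)<r\},\qquad
\mc M_{v,w}(r)=\int_{G_{<r}}|\la \pi(g)v,w\ra|^2dg.$$

Kazhdan and Yom Din conjecture that every tempered $\pi$ satisfies the Schur orthogonality relations, for all vectors, once the integral over $G_{<r}$ is divided by a suitable power of $r$ (\cite{ky}, Conjecture 1.2). They prove this for the representation induced from the trivial character of a minimal parabolic subgroup, for $SL_2(\mb R)$, and for $PGL_2$ over $p$-adic fields with $p$ odd. The case of $SL_2(\mb R)$ uses the estimates of \cite{bcnt}. The relations for $K$-finite vectors are proved in \cite{ky} over non-archimedean fields, and by Aubert and La Rosa over $\mb R$ (\cite{al}). An effective form of the resulting character formula is the subject of \cite{agks}. Hyperbolic groups are treated in \cite{bg}. Kazhdan and Yom Din also ask whether, for an arbitrary irreducible unitary $\pi$, there is a vector $v_0$ with
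\begin{equation}\label{question}
\limsup_{r\to\infty}\ \mc M_{v,w}(r)/\mc M_{v_0,v_0}(r)<\infty\qquad(\forall\ v,w)
\end{equation}
(\cite{ky}, Question 1.15). The estimates for arbitrary vectors due to Cowling, Haagerup and Howe (\cite{chh}) and to Cowling (\cite{cowling}) capture the exponential rate of $\mc M_{v,w}(r)$, but in general not the power of $r$. As far as we know, both the conjecture and the question have remained open. In this paper we settle both, over every local field.

Our approach to nontempered representations has a parallel in He's work on theta correspondences (\cite{he}). He bounds the matrix coefficients of a theta lift by a {\it twisted integral}, in which the growth of the initial representation is integrated against a kernel depending on two Cartan projections. A fraction of the decay of the kernel is moved from one variable to the other, and what remains is integrated in the coordinates given by the simple roots. The new exponent then solves a linear optimization problem. We use a similar transfer of decay for the kernel of parabolic induction. The bounds in \cite{he} lose an arbitrarily small amount in the exponent, which would be fatal here. We avoid the loss by estimating the kernel in each of its two variables and combining the results in a Schur test. Our optimization problem is that of maximizing the Langlands parameter on a polytope, and the face on which the maximum is attained determines the power of $r$.

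The tempered case supplies the initial estimate. We deduce it from the Plancherel theorem by two classical devices of approximation theory, an inequality of Nikolskii type and the Fej\'er kernel. To pass from an induced representation to its unitary quotient we compare spectral radii, an idea which goes back to \cite{chh}, \cite{sw} and \cite{cowling}.

\section{Main Results}

\subsection{Notations}
Let $F$ be a local field of any characteristic. Let $G$ be the group of $F$-points of a connected semisimple group over $F$. Complex groups are regarded as real groups. Vectors of a unitary representation are vectors of its Hilbert space, with no regularity assumed.

Fix a maximal split torus, a minimal parabolic subgroup $P_0=M_0N_0$ containing it, and a maximal compact subgroup $K$ in good position (special, if $F$ is non-archimedean). Let $\f a$ be the real span of the cocharacters of the torus, with a Euclidean norm invariant under the Weyl group $W$. For a standard parabolic subgroup $P=MN$, let $A_M$ be the split center of $M$, let $K_M=K\cap M$, and let $H_M:M\to\f a_M\subseteq\f a$ be the usual homomorphism. Linear forms on $\f a_M$ are extended by zero on its orthogonal complement, and we write $m^{\nu}=e^{\nu(H_M(m))}$. The half sum of the positive roots is $\rho=\rho_M+\rho_P$. We normalize Haar measures so that $K$ has volume one and $dg=dm\,dn\,dk$ for $g=mnk$.

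Let $X(g)\in\f a$ be the Cartan projection. It is the dominant vector $H_{M_0}(m_0)$ for which $g\in Km_0K$. Let $X_M(m)\in \f a$ be the Cartan projection for $M$. Put
$$\Omega=\{Y\in\f a\mid |\alpha(Y)|\le1\mbox{ for all roots }\alpha\},\qquad B(r)=\{g\mid X(g)\in r\Omega\}.$$
Then $B(r-c)\subseteq G_{<r}\subseteq B(r+c)$ for a constant $c$. The two families of balls are thus interchangeable in all estimates up to a constant factor. The letters $c$ and $C$ denote positive constants which may change from line to line.

If $\sigma$ is a unitary representation of $M$, then $I_P(\sigma,\nu)$ is the representation by right translation on functions satisfying
$$u(mng)=m^{\rho_P+\nu}\sigma(m)u(g).$$
We give it the $L^2$ norm on $K$.

\subsection{Tempered Representations}
Let $\sigma$ be an irreducible tempered representation of $G$. It is a summand of $I_Q(\xi,0)$ for a parabolic subgroup $Q=LU$ and a discrete series representation $\xi$ of $L$. Let $\mu(\lambda)$ be the Plancherel density at $I_Q(\xi,i\lambda)$. It is real analytic and nonnegative. Let $2k$ be its order of vanishing at $\lambda=0$, and put
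$$d(\sigma)=\dim\f a_L+2k.$$

\begin{thm}\label{tempered}
Let $d=d(\sigma)$.
\begin{enumerate}
\item For $r\ge1$ and $f\in L^2(G)$ supported in $B(r)$, the Hilbert--Schmidt norm of $\sigma(f)$ satisfies
$$\|\sigma(f)\|_{HS}^2\le Cr^{d}\|f\|_2^2.$$
\item There is a vector $v$ with $\mc M_{v,v}(r)\ge cr^{d}$ for all large $r$.
\end{enumerate}
\end{thm}

From this we obtain the conjecture of Kazhdan and Yom Din, together with the value of the exponent.

\begin{thm}\label{schur}
There is a constant ${\bf f}(\sigma)>0$ such that, for all vectors $v_1,v_2,v_3,v_4$,
$$\lim_{r\to\infty}\frac1{r^{d(\sigma)}}\int_{G_{<r}}\la\sigma(g)v_1,v_2\ra\overline{\la\sigma(g)v_3,v_4\ra}\,dg
=\frac{\la v_1,v_3\ra\overline{\la v_2,v_4\ra}}{{\bf f}(\sigma)}.$$
\end{thm}

\subsection{Unitary Representations}
By the Langlands classification (see \cite{bw}, Chapters IV and XI), an irreducible unitary representation $\pi$ is a quotient of some $I_P(\sigma,\nu)$ and a subrepresentation of $I_{\bar P}(\sigma,\nu)$. Here $\bar P$ is opposite to $P$, $\sigma$ is an irreducible tempered representation of $M$, and $\nu\in\f a_M^*$ satisfies
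\begin{equation}\label{positive}
\nu(\alpha^\vee)>0\qquad\mbox{for every root $\alpha$ of $N$.}
\end{equation}
Put
$$\kappa(\pi)=\max_{Y\in\Omega}\nu(Y).$$
If $\pi$ is tempered, then $\kappa(\pi)=0$ and $d(\pi)$ is defined above. Otherwise, the integer $d(\pi)\ge0$ is defined in Section 5.

\begin{thm}[Main Theorem]\label{main}
Let $\pi$ be an irreducible unitary representation of $G$. Put $\kappa=\kappa(\pi)$ and $d=d(\pi)$.
\begin{enumerate}
\item There is a constant $C$ such that, for all $v,w$ and all $r\ge1$,
$$\mc M_{v,w}(r)\le Ce^{2\kappa r}r^d\,\|v\|^2\|w\|^2.$$
\item For all nonzero $v,w$,
$$\liminf_{r\to\infty}\ e^{-2\kappa r}r^{-d}\mc M_{v,w}(r)>0.$$
\end{enumerate}
In particular, (\ref{question}) holds for every nonzero $v_0$.
\end{thm}

\section{Growth of Tempered Representations}

\subsection{Cartan and Iwasawa Projections}
Put $H(n_0m_0k)=\bar H(\bar n_0m_0k)=H_{M_0}(m_0)$, where $n_0\in N_0$, $\bar n_0\in\bar N_0$, $m_0\in M_0$ and $k\in K$. We use four standard facts.

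\begin{itemize}
\item[(C1)] $H(g)$ and $\bar H(g)$ lie in the convex hull of $WX(g)$ (\cite{kostant}; \cite{bt}, 4.4.4). A dominant linear form attains its maximum on this hull at $X(g)$.
\item[(C2)] $\|X(xgy)-X(g)\|\le\|X(x)\|+\|X(y)\|$, and similarly for $X_M$ (see \cite{kassel}).
\item[(C3)] Fix a large $c_0$. For dominant $Y$, the volume of
$$D(Y)=\{g\mid\|X(g)-Y\|\le c_0\}$$
lies between two constant multiples of $e^{2\rho(Y)}$. For every $Y\in \f a$, the analogous subset of $M$ has volume at most $Ce^{2\rho_M(Y)}$. Let $M^+$ be the set of $m$ with $\alpha(X_M(m))\ge1$ for all roots $\alpha$ of $N$. If $\Phi\ge0$ is $K$-biinvariant, then
$$\int_{M^+}\Phi(m)m^{2\rho_P}dm\le C\int_G\Phi(g)dg.$$
These statements follow from the integration formula for the Cartan decomposition (\cite{wallach}, Chapter 2; \cite{wald}, I.1).
\item[(C4)] The Gindikin--Karpelevich integral $\int_Ne^{-(\rho+\zeta)(\bar H(n))}dn$ converges if $\zeta\in\f a^*$ and $\zeta(\alpha^\vee)>0$ for all roots $\alpha$ of $N$ (\cite{wallach}, Chapter 10; \cite{wald}, IV.2).
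\end{itemize}

\begin{lem}\label{hull}
For each $m\in M$ there is $k\in K_M$ such that, for all $n\in N$, both $X_M(m)$ and $X_M(m)+\bar H(knk^{-1})$ lie in the convex hull of $WX(mn)$.
\end{lem}
Proof: Write $m=k_1m_0k$ with $k_1,k\in K_M$ and $H_{M_0}(m_0)=X_M(m)$. Put $g=m_0knk^{-1}$. Then $X(g)=X(mn)$, and the two vectors are $H(g)$ and $\bar H(g)$. Apply (C1). Q.E.D.
\\

For $f\in C_c^\infty(G)$ and $k,k'\in K$, define
$$f_{k,k'}(m)=m^{\rho_P}\int_Nf(k^{-1}mnk')\,dn.$$
If $f$ is supported in $B(r)$, then by Lemma \ref{hull}, $f_{k,k'}(m)=0$ unless $X_M(m)\in r\Omega$. The action of $f$ in $I_P(\sigma,\nu)$ is
\begin{equation}\label{kernel}
(I_P(\sigma,\nu)(f)u)(k)=\int_K\int_Mf_{k,k'}(m)\,m^\nu\sigma(m)u(k')\,dm\,dk'.
\end{equation}

\begin{lem}\label{onepair}
Suppose that part 1 of Theorem \ref{main} holds for $\pi$, and that part 2 holds for one pair $v',w'$. Then part 2 holds for every pair of nonzero vectors $v,w$.
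\end{lem}
Proof: The function $\mc M_{v',w'}(r)^{1/2}$ is a seminorm in each vector. So by part 1, part 2 persists under small changes of $v'$ and $w'$. Since $\pi$ is irreducible, we may assume that $v'=\pi(h_1)v$ and $w'=\pi(h_2)w$ with $h_1,h_2\in C_c^\infty(G)$. Minkowski's inequality then gives $\mc M_{v',w'}(r)\le C\mc M_{v,w}(r+c)$. Q.E.D.

\subsection{The Plancherel Theorem}
Let $(Q,\xi)$ be as in 2.2. Put $\Lambda=H_L(L)$. This is $\f a_L$ if $F=\mb R$, and a lattice in $\f a_L$ otherwise. Its dual group $\hat\Lambda$ is a quotient of $\f a_L^*$. Write $\Pi_\lambda=I_Q(\xi,i\lambda)$ for $\lambda\in\hat\Lambda$. We call this family a series. The twists of $\xi$ which are conjugate to one another correspond to the orbits of a finite group $\Gamma$ of affine isometries of $\hat\Lambda$. Both $\mu$ and the unitary class of $\Pi_\lambda$ are $\Gamma$-invariant.

We need the following results of Harish-Chandra and Arthur. See \cite{hc} and \cite{arthur} for $F=\mb R$, and \cite{wald}, Sections V, VII and VIII, for non-archimedean $F$.

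\begin{itemize}
\item[(P1)] $\|f\|_2^2$ is the sum, over all series up to conjugacy, of positive constants times
$$\int_{\hat\Lambda}\|\Pi_\lambda(f)\|_{HS}^2\,\mu(\lambda)\,d\lambda.$$
\item[(P2)] There is a product formula $\mu(\lambda)=\prod_\alpha\mu_\alpha(\lambda(h_\alpha))$ over the reduced roots of $(Q,A_L)$, with nonzero $h_\alpha\in\Lambda$. Each $\mu_\alpha$ is a nonzero, nonnegative, real analytic function on $\mb R$. For non-archimedean $F$ it has period $2\pi$. For $F=\mb R$ it has finitely many zeros and is bounded away from zero outside a compact set.
\item[(P3)] Let $e_\tau$ be the idempotent of a $K$-type $\tau$, and let $\beta\in C_c^\infty(\hat\Lambda)$ be $\Gamma$-invariant. There is a function $h$ in the Harish-Chandra Schwartz space $\mc C(G)$ such that $\Pi_\lambda(h)=\beta(\lambda)\Pi_\lambda(e_\tau)$, and $h$ acts by zero in all other series.
\end{itemize}
We also use that $C_c^\infty(G)$ is dense in $\mc C(G)$, and that two maps on $\mc C(G)$ are continuous. The first is the supremum of the operator norms of $f$ over the tempered dual. The second sends $f$ to the smooth function $\lambda\mapsto\Pi_\lambda(e_\tau*f*e_\tau)$.

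\subsection{The Upper Bound}
\begin{lem}\label{nikolskii}
Let $\varphi$ be a continuous function on $\Lambda$ supported in $\{\|Y\|\le R\}$, with $R\ge1$. Its Fourier transform satisfies
$$|\hat\varphi(0)|^2\le CR^{\dim\f a_L+2k}\int_{\hat\Lambda}|\hat\varphi(\lambda)|^2\mu(\lambda)\,d\lambda.$$
\end{lem}
Proof: If $F=\mb R$, rescale the $h_\alpha$ so that all zeros of the $\mu_\alpha$ lie in $(-2\pi,2\pi)$. To a zero $t$ of $\mu_\alpha$ of order $2j$, taken modulo $2\pi$ in the non-archimedean case, attach the factor $(e^{i(\lambda(h_\alpha)-t)}-1)^j$. By (P2), the squared absolute value of the product of all these factors is at most $C\mu$. Separating the zeros $t=0$ from the others, we obtain
$$|\hat b(\lambda)|^2\prod_{j=1}^k|e^{i\lambda(h_j)}-1|^2\le C\mu(\lambda).$$
Here each $h_j$ is one of the $h_\alpha$, and $b$ is a finitely supported measure on $\Lambda$ with $\hat b(0)\ne0$.

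Let $T$ be the translation by $h_j$, and let $\psi$ be supported in a ball of radius $CR$. Then $\psi$ and $T^n\psi$ have disjoint supports for some $n\le C'R$. Hence
$$\|\psi\|_2\le\|(T^n-1)\psi\|_2\le C'R\,\|(T-1)\psi\|_2.$$
Apply this $k$ times, starting from $b*\varphi$. By Parseval's formula,
$$\|b*\varphi\|_2^2\le CR^{2k}\int|\hat\varphi|^2\mu.$$
Finally, $|\hat b(0)\hat\varphi(0)|^2\le CR^{\dim\f a_L}\|b*\varphi\|_2^2$ by the Cauchy--Schwarz inequality. Q.E.D.
\\

Proof of Theorem \ref{tempered}, part 1: By approximation we may assume $f\in C_c^\infty(G)$, at the cost of replacing $r$ by $r+1$. Take an orthonormal basis of $K$-finite vectors for the common Hilbert space of the $\Pi_\lambda$. By (\ref{kernel}), each matrix entry of $\Pi_\lambda(f)$ is the Fourier transform of a continuous function on $\Lambda$ supported in $r\Omega$. Apply Lemma \ref{nikolskii} to every entry and add. By (P1),
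$$\|\sigma(f)\|_{HS}^2\le\|\Pi_0(f)\|^2_{HS}\le Cr^d\int\|\Pi_\lambda(f)\|_{HS}^2\,\mu(\lambda)d\lambda\le Cr^d\|f\|_2^2.$$
Q.E.D.

\subsection{The Lower Bound}
Fix a $K$-type $\tau$ of $\sigma$. Choose $0<\epsilon<1$ so that the balls of radius $2\epsilon$ around the points of $\Gamma\cdot0$ are embedded and disjoint.

\begin{lem}\label{peak}
There is a self-adjoint $z\in C_c^\infty(G)$ such that $\Pi_0(z)=\Pi_0(e_\tau)$ and
$$\|\Pi_\lambda(z)\|\le1-\|\lambda\|^2/2\qquad(\|\lambda\|\le\epsilon).$$
Moreover, $z$ has norm at most $1-\epsilon^2/2$ in $\Pi_\lambda$ for $\lambda$ outside the $\Gamma$-orbit of this ball, and in every member of every other series.
\end{lem}
Proof: Choose a $\Gamma$-invariant $\beta \in C_c^\infty(\hat\Lambda)$ which equals $1-\|\lambda\|^2$ on the ball and takes values in $[0,1-\epsilon^2]$ outside its orbit. Let $h$ be as in (P3). It lies in the real vector space $\mc E$ of self-adjoint elements of $e_\tau*\mc C(G)*e_\tau$. The compactly supported elements form a dense subspace $\mc E_c$ of $\mc E$.

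Let $j(f)$ be the $1$-jet of $\Pi_\lambda(f)$ at $\lambda=0$. The map $j$ is continuous and has finite rank on $\mc E$. Hence $j(\mc E_c)=j(\mc E)$, and $j$ has a linear section with values in $\mc E_c$. Correcting approximations to $h$ by this section, we find $z\in\mc E_c$ arbitrarily close to $h$ with $j(z)=j(h)$. If $z$ is close enough, then $z-h$ has norm at most $\epsilon^2/2$ in all tempered representations. By Taylor's formula, it also has norm at most $\|\lambda\|^2/2$ in $\Pi_\lambda$ for $\|\lambda\|\le\epsilon$. Q.E.D.
\\

Proof of Theorem \ref{tempered}, part 2: Define the Fej\'er polynomial $T_n$ of degree $n-1$ by
$$T_n(\cos\theta)=\left(\frac{\sin(n\theta/2)}{n\sin(\theta/2)}\right)^2.$$
Then $T_n(1)=1$, and on $[-1,1]$ we have $0\le T_n(x)\le\min(1,2n^{-2}(1-x)^{-1})$. Fix an integer $l>d/4$, and let $f_n$ be the polynomial $xT_n(x)^l$ evaluated at $z$ in the convolution algebra. By (C2), $f_n$ is supported in $G_{<Cn}$.

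Near $0$ we have $\mu(\lambda)\le C\|\lambda\|^{2k}$. So (P1) and Lemma \ref{peak} give
$$\|f_n\|_2^2\le Cn^{-4l}\|z\|_2^2+C\int_{\|\lambda\|\le\epsilon}\min\Big(1,\frac4{n^2\|\lambda\|^2}\Big)^{2l}\|\lambda\|^{2k}d\lambda\le Cn^{-d}.$$
Let $v$ be a unit vector of type $\tau$ in $\sigma$. Then $\sigma(f_n)v=v$. Therefore
$$1=|\la\sigma(f_n)v,v\ra|^2\le\|f_n\|_2^2\,\mc M_{v,v}(Cn)\le C'n^{-d}\mc M_{v,v}(Cn).$$
Since $\mc M_{v,v}$ is increasing, the assertion follows. Q.E.D.
\\

Taking $f$ to be $\overline{\la\sigma(g)v,w\ra}$ on a ball and zero elsewhere, we see that part 1 of Theorem \ref{tempered} implies part 1 of Theorem \ref{main} for $\sigma$. By Lemma \ref{onepair}, the Main Theorem is now proved for tempered representations.

\section{Twisted Integrals}
In this section, $P=MN$ is a standard parabolic subgroup and $\nu\in\f a_M^*$ satisfies (\ref{positive}). Put $\chi=\rho+\nu$. This form is positive on all positive coroots. Define
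$$E(g)=e^{-\chi(X(g))},\qquad \Psi(mnk)=e^{(\nu+\rho_P-\rho_M)(X_M(m))}.$$
We study the integrals $\int_NE(mn)\,dn$ and $\int_K\Psi(kg)\,dk$. The first converges with a fraction of its exponent to spare. We spend this fraction to estimate the second.

\subsection{Integration over $N$}
\begin{lem}\label{twistN}
There is $0<\eta<1$ such that, for $t=0$ and $t=\eta$,
$$\int_NE(mn)^{1-t}dn\le Ce^{-(1-t)\chi(X_M(m))}\qquad(\forall\ m\in M).$$
\end{lem}
Proof: By Lemma \ref{hull}, $\chi(X(mn))\ge\chi(X_M(m))+\chi(\bar H(knk^{-1}))$ for some $k\in K_M$ depending only on $m$. Conjugation by $k$ preserves $dn$. So it suffices that
$$\int_Ne^{-(1-t)\chi(\bar H(n))}dn<\infty.$$
We have $(1-t)\chi=\rho+\zeta$ with $\zeta=(1-t)\nu-t\rho$. By (\ref{positive}), $\zeta$ satisfies the hypothesis of (C4) when $t$ is small. Q.E.D.

\subsection{Integration over $K$}
\begin{lem}\label{twistK}
For all $g\in G$,
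$$\Phi(g):=\int_K\Psi(kg)\,dk\le Ce^{(\nu-\rho)(X(g))}.$$
\end{lem}
Proof: The function $\Phi$ is $K$-biinvariant. By (C2) for $M$, right translation by an element of a fixed compact set changes $\Psi$, and hence $\Phi$, by a bounded factor. Put $Y=X(g)$. It follows that $\Phi(g)\le C\Phi(g')$ for all $g'\in D(Y)$. By (C3),
\begin{equation}\label{average}
\Phi(g)\le Ce^{-2\rho(Y)}\int_{D(Y)}\Psi(g')\,dg'=Ce^{-2\rho(Y)}\int_M\Psi(m)V(m)\,dm,
\end{equation}
where $V(m)$ is the volume of $\{n\in N\mid mn\in D(Y)\}$.

On this set, $E(mn)\ge ce^{-\chi(Y)}$. So Lemma \ref{twistN} with $t=\eta$ gives
$$V(m)\le Ce^{(1-\eta)\chi(Y-X_M(m))}.$$
Now use the simple coroots as coordinates, and write $Y-Y'=\sum_jt_j\alpha_j^\vee$ for $Y'\in\f a$. Applying Lemma \ref{hull} to the fundamental weights, we see that $V(m)=0$ unless the coordinates $t_j$ of $Y-X_M(m)$ are all at least $-c$. Integrate over $M$ by (C3). The factor $e^{2\rho_M}$ combines with $\Psi$ to give $e^\chi$. Hence
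\begin{equation*}
\begin{split}
\int_M\Psi(m)V(m)\,dm&\le C\int_{\{t_j\ge-c'\}}e^{\chi(Y')}e^{(1-\eta)\chi(Y-Y')}dY'\\
&=C'e^{\chi(Y)}\prod_j\int_{-c'}^\infty e^{-\eta\chi(\alpha_j^\vee)t_j}dt_j.
\end{split}
\end{equation*}
Each integral converges. Substituting in (\ref{average}) proves the lemma. Q.E.D.

\subsection{A Weighted Inequality}
\begin{thm}\label{radon}
For all $f\in C_c^\infty(G)$,
$$\int_K\int_K\int_M|f_{k,k'}(m)|^2m^{2\nu}\,dm\,dk\,dk'\le C\int_G|f(g)|^2e^{2\nu(X(g))}dg.$$
\end{thm}
Proof: Apply the Cauchy--Schwarz inequality on $N$ with weight $E(mn)$. By Lemma \ref{twistN} with $t=0$,
$$|f_{k,k'}(m)|^2m^{2\nu}\le C\Psi(m)\int_N|f(k^{-1}mnk')|^2E(mn)^{-1}dn.$$
Integrate in $m$, $k'$ and $k$. Since $E$ is $K$-biinvariant, the right side becomes
$$C\int_K\int_G|f(k^{-1}g)|^2E(g)^{-1}\Psi(g)\,dg\,dk=C\int_G|f(g)|^2E(g)^{-1}\Phi(g)\,dg.$$
By Lemma \ref{twistK}, $E(g)^{-1}\Phi(g)\le Ce^{2\nu(X(g))}$. Q.E.D.

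\section{The Exponent $d(\pi)$ and Examples}
In Sections 5 and 6, $\pi$ is a nontempered irreducible unitary representation with Langlands data $(P,\sigma,\nu)$, and $\kappa=\kappa(\pi)$.

\subsection{The Simple Factors of $M$}
Let $M_1,\ldots,M_s$ be the groups of $F$-points of the almost $F$-simple factors of the simply connected cover of the derived group of $M$. The natural map
$$\iota:\tilde M=A_M\times M_1\times\cdots\times M_s\longrightarrow M$$
has finite kernel. Its image is closed, normal and cocompact (\cite{margulis}, I.2.3).

The representation $\sigma\circ\iota$ is a finite direct sum of irreducible representations which are conjugate under $M$. This is Clifford theory for $F=\mb R$, and a theorem of Silberger otherwise (\cite{silberger}). Each summand is the tensor product of a unitary character of $A_M$ with irreducible representations $\sigma_i$ of the $M_i$. The $\sigma_i$ are tempered, because restriction to a closed subgroup preserves temperedness. Put
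$$d_i=d(\sigma_i).$$
Conjugation by an element of $M$ moves Cartan projections by a bounded amount. So by Theorem \ref{tempered}, $d_i$ does not depend on the summand.

We have an orthogonal decomposition $\f a=\f a_M\oplus\f a^1\oplus\cdots\oplus\f a^s$, where $\f a^i$ is spanned by the coroots of $M_i$. Accordingly we write $X_M(m)=H_M(m)+\sum_iX^i(m)$.

\subsection{The Extremal Face}
Let $\mc F$ be the face of $\Omega$ on which $\nu=\kappa$. Let $Y_0$ be its barycenter, and let $\f f$ be the linear span of $\mc F-Y_0$. Put
$$\f f_M=\f f\cap\f a_M,\qquad J=\{i\mid 0\neq\f a^i\subseteq\f f\}.$$

\begin{lem}\label{face}
\begin{enumerate}
\item $Y_0\in\f a_M$ and $\f f=\f f_M\oplus\bigoplus_{i\in J}\f a^i$.
\item The roots of $N$ are nonnegative on $\mc F$.
\item For $Y\in r\Omega$, the distance from $Y$ to $r\mc F$ is at most $C(\kappa r-\nu(Y))$.
\end{enumerate}
\end{lem}
Proof: The Weyl group of $M$ fixes $\nu$, so it preserves $\mc F$. Its space of invariants is $\f a_M$, and the nonzero $\f a^i$ are pairwise inequivalent nontrivial irreducible modules. This proves 1. If $Y\in\mc F$ and $\alpha$ is a root of $N$, then
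$$\kappa\ge\nu(s_\alpha Y)=\kappa-\alpha(Y)\nu(\alpha^\vee).$$
This proves 2. For 3, take $r=1$ and write $Y$ as a convex combination of vertices of $\Omega$. The vertices outside $\mc F$ have total weight at most $C(\kappa-\nu(Y))$. The general case follows by scaling. Q.E.D.

\begin{defn}
We put $d(\pi)=\dim\f f_M+\sum_{i\in J}d_i$.
\end{defn}

\subsection{Examples}
{\bf Example 1}: For $SL_2(\mb R)$, the discrete series have $d=0$. The spherical principal series with parameter $0$ has $d=3$. All other tempered representations have $d=1$.
\\

\noindent{\bf Example 2}: For the trivial representation of a noncompact $G$, we have $\nu=\rho$ and $d=\dim\mc F$. The Main Theorem gives the familiar order of growth of the volume of $G_{<r}$.
\\

\noindent{\bf Example 3}: Let $G=Sp_{2n}(\mb R)$, so that $\Omega=[-\frac12,\frac12]^n$. Let $\pi$ be the spherical complementary series with parameter
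$$\nu=(\overbrace{t,\ldots,t}^{p},\overbrace{0,\ldots,0}^{q}),\qquad 0<t<1/2,\quad p\ge1.$$
Then $M=GL_p(\mb R)\times Sp_{2q}(\mb R)$ and $\mc F=\{\frac12\}^p\times[-\frac12,\frac12]^q$. Only the symplectic factor contributes to $d$. Thus $\mc M_{v,w}(r)$ has exact order $e^{ptr}r^{q(2q+1)}$.

\section{Estimates on Langlands Quotients}
Throughout this section, $d=d(\pi)$.

\subsection{Growth Control on $\sigma$}
For a nonempty bounded Borel set $Z\subseteq\f a_M$, let $Z[c]$ be its $c$-neighborhood in $\f a_M$. Let $|Z|$ be the volume of $Z[1]$. For ${\bf t}=(t_1,\ldots,t_s)$, put
$$S(Z,{\bf t})=\{m\in M\mid H_M(m)\in Z,\ \|X^i(m)\|\le t_i\ \ \forall\, i\}.$$

\begin{lem}\label{box}
\begin{enumerate}
\item If all $t_i\ge1$, then for all $u,u'$,
$$\int_{S(Z,{\bf t})}|\la\sigma(m)u,u'\ra|^2dm\le C|Z|\prod_it_i^{d_i}\,\|u\|^2\|u'\|^2.$$
\item There are a constant $c_1$ and a nonempty open set $\mc U$ of vectors such that, for $u,u'\in\mc U$ and all $t_i\ge c_1$,
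$$\int_{S(Z[c_1],{\bf t})}|\la\sigma(m)u,u'\ra|^2dm\ge c|Z|\prod_it_i^{d_i}.$$
\end{enumerate}
The constants do not depend on $Z$ or ${\bf t}$.
\end{lem}
Proof: Consider first the corresponding product sets in $\tilde M$. The integrand does not depend on the coordinate in $A_M$. That coordinate contributes a factor at most $C|Z|$, and at least $c|Z|$ once $Z$ is enlarged by a fixed amount.

By Theorem \ref{tempered}, the map $f\mapsto\sigma_i(f)$ from $L^2$ of the ball of radius $t_i$ to the Hilbert--Schmidt operators has norm at most $Ct_i^{d_i/2}$. Norms multiply under tensor products of Hilbert space operators. This gives 1 on $\tilde M$ for each summand of $\sigma\circ\iota$, and hence for their sum. Let $u_0$ be the tensor product, in one summand, of the vectors in part 2 of Theorem \ref{tempered}. Then 2 holds on $\tilde M$ for $u=u'=u_0$. By 1, it holds with a smaller constant for all $u,u'$ near $u_0$.

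To pass to $M$, integrate first over the cosets $x\,\iota(\tilde M)$ and then over the compact quotient. We have
$$\la\sigma(x\iota(\tilde m))u,u'\ra=\la\sigma(\iota(\tilde m))u,\sigma(x)^{-1}u'\ra.$$
The representatives $x$ may be taken in a compact set. By (C2), they move $X_M$ by a bounded amount. This proves 1. For 2, keep only the cosets of those $x$ which lie in a small neighborhood of the identity, so that $\sigma(x)^{-1}u'$ stays near $u_0$. Q.E.D.

\begin{lem}\label{weighted}
For $r\ge1$ and unit vectors $u,u'$,
$$\int_{\{X_M(m)\in r\Omega\}}m^\nu|\la\sigma(m)u,u'\ra|^2dm\le Ce^{\kappa r}r^d.$$
\end{lem}
Proof: Divide the domain into the pieces
$$j\le\kappa r-\nu(H_M(m))<j+1\qquad(j=0,1,2,\ldots).$$
By Lemma \ref{face}, the $j$-th piece lies in a set $S(Z_j,{\bf t})$ with $t_i=Cr$ for $i\in J$ and $t_i=C(j+1)$ for $i\notin J$. Here $Z_j$ is the $C(j+1)$-neighborhood of a ball of radius $Cr$ in $rY_0+\f f_M$. Thus $|Z_j|\le Cr^{\dim\f f_M}(j+1)^{\dim\f a_M}$. By Lemma \ref{box}, this piece contributes at most $Ce^{\kappa r-j}(j+1)^br^d$ for a fixed $b$. Sum over $j$. Q.E.D.

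\subsection{The Upper Bound for $\pi$}
Proof of Theorem \ref{main}, part 1: Write $I=I_P(\sigma,\nu)$. Let $f\in C_c^\infty(G)$ be supported in $B(r)$. By the Cauchy--Schwarz inequality and Lemma \ref{weighted},
$$\Big\|\int_Mf_{k,k'}(m)m^\nu\sigma(m)dm\Big\|^2\le Ce^{\kappa r}r^d\int_M|f_{k,k'}(m)|^2m^\nu dm.$$
By (\ref{kernel}), $\|I(f)\|^2$ is at most the integral of the left side over $K\times K$. Apply Theorem \ref{radon} with $\nu/2$ in place of $\nu$. Since $\nu(X(g))\le\kappa r$ on $B(r)$, we obtain
\begin{equation}\label{standard}
\|I(f)\|^2\le Ce^{2\kappa r}r^d\|f\|_2^2.
\end{equation}
The function $f^*(g)=\overline{f(g^{-1})}$ is also supported in $B(r)$ and satisfies the same estimate.

Suppose that $f$ is $K$-finite on both sides. Since $\pi$ is unitary, $\pi(f^**f)$ is a positive operator of finite rank, and $\|\pi(f)\|^2$ is one of its eigenvalues. The module of $K$-finite vectors of $\pi$ is a quotient of that of $I$. So this number is also an eigenvalue of the finite rank operator $I(f^**f)$. By (\ref{standard}),
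$$\|\pi(f)\|^2\le\|I(f^*)\|\,\|I(f)\|\le Ce^{2\kappa r}r^d\|f\|_2^2.$$
Every function in $L^2(B(r))$ is a limit of $K$-finite test functions supported in $B(r+1)$. So the inequality holds on $L^2(B(r))$. Apply it to the restriction of $\overline{\la\pi(g)v,w\ra}$ to $B(r)$. Q.E.D.

\subsection{The Lower Bound for $\pi$}
The argument is a mean square version of Langlands' computation of the leading term of a matrix coefficient.
\\

Proof of Theorem \ref{main}, part 2: Regard the smooth vectors of $\pi$ as functions in $I_{\bar P}(\sigma,\nu)$. The Hermitian adjoint of this embedding maps the smooth vectors of $I_{\bar P}(\sigma,-\nu)$ to smooth vectors of $\pi$. For $F=\mb R$, both statements use the theorem of Casselman and Wallach that maps of Harish-Chandra modules extend continuously to smooth vectors (\cite{wallach}, Chapter 11).

The values $v(1)$ form a nonzero $M$-stable subspace of $\sigma$, which is therefore dense. Choose $v$ with $v(1)\in\mc U$, and a smooth vector $u'\in\mc U$. Let $\psi\in C_c^\infty(N)$ be nonnegative with integral one. The function $\psi(n)u'$ on $N$ extends to a smooth vector of $I_{\bar P}(\sigma,-\nu)$ supported in $\bar PN$. Let $w$ be its image in $\pi$. Computing the invariant pairing on $N$, we get
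\begin{equation}\label{leading}
m^{\rho_P-\nu}\la\pi(m)v,w\ra=\int_N\la\sigma(m)v(m^{-1}nm),u'\ra\psi(n)\,dn.
\end{equation}

We next choose a region in $M$. Fix a small $\epsilon>0$ and a vector $Y_1\in\f a_M$ on which all roots of $N$ are large. Put
$$Z_r=Y_1+rY_0+\{Y\in\f f_M\mid\|Y\|\le\epsilon r\},\qquad S_r=S(Z_r[c_1],{\bf t}),$$
where $t_i=\epsilon r$ for $i\in J$ and $t_i=c_1$ otherwise. The point $Y_0$ is in the relative interior of $\mc F$. So if $\epsilon$ is small, $X_M(S_r)$ lies within distance $(s+1)c_1$ of $Y_1+r\mc F$. By Lemma \ref{face}, if $Y_1$ is large enough, then
$$S_r\subseteq M^+\cap B(r+C),\qquad m^\nu\ge ce^{\kappa r}\quad(m\in S_r).$$
By Lemma \ref{box}, for large $r$,
\begin{equation}\label{mainterm}
\int_{S_r}|\la\sigma(m)v(1),u'\ra|^2dm\ge cr^d.
\end{equation}

We claim that the right side of (\ref{leading}) satisfies the same lower bound if $\psi$ has small support. The maps $n\mapsto m^{-1}nm$, for $m\in M^+$, are equicontinuous at the identity. Thus $m^{-1}({\rm supp}\,\psi)m$ can be kept in any given neighborhood of $1$. For non-archimedean $F$, the function $v$ is constant near $1$, and the claim follows. For $F=\mb R$, cut off $v$ and expand it in a Fourier series on a cube in the Lie algebra of $N$. Near $0$ this gives
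$$v(\exp T)=\sum_je^{ij\cdot T}u_j,\qquad\sum_j(1+\|j\|)\|u_j\|<\infty.$$
For $\|T\|\le\delta$, it follows that
$$|\la\sigma(m)(v(\exp T)-v(1)),u'\ra|\le\delta\sum_j\|j\|\,|\la\sigma(m)u_j,u'\ra|.$$
By Minkowski's inequality and part 1 of Lemma \ref{box}, the right side has norm at most $C\delta r^{d/2}$ in $L^2(S_r)$. Here $C$ does not depend on $\delta$ or $r$. Comparing with (\ref{mainterm}) for small $\delta$ proves the claim. Therefore
\begin{equation}\label{onM}
\int_{S_r}|\la\pi(m)v,w\ra|^2m^{2\rho_P}dm\ge ce^{2\kappa r}r^d.
\end{equation}

It remains to pass from $M$ to $G$. Every smooth vector has the form $\pi(h)v'$ with $h\in L^2(K)$. Indeed, for non-archimedean $F$ take for $h$ the idempotent of a small open subgroup. For $F=\mb R$ take the kernel of a large negative power of $1+\Delta_K$, where $\Delta_K$ is the nonnegative Laplacian. Hence there are $v',w'$ such that
$$|\la\pi(g)v,w\ra|^2\le\int_K\int_K|\la\pi(kgk')v',w'\ra|^2dk\,dk'\qquad(\forall\ g\in G).$$
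Apply the last assertion of (C3) to the right side, restricted to $B(r+C)$. With (\ref{onM}), it gives $\mc M_{v',w'}(r+C')\ge ce^{2\kappa r}r^d$ for large $r$. Lemma \ref{onepair} completes the proof. Q.E.D.

\section{Asymptotic Schur Orthogonality}
Let $\sigma$ be an irreducible tempered representation of $G$, and put $d=d(\sigma)$.

\subsection{The Conjecture of Kazhdan and Yom Din}
We use two results of \cite{ky}.
\begin{itemize}
\item (Theorem 1.7) There is an integer ${\bf d}\ge0$ such that $r^{-\bf d}\mc M_{v,w}(r)$ has a finite positive limit for all nonzero $K$-finite $v,w$.
\item (Proposition 1.14) The orthogonality relations hold for all vectors, with some integer exponent, if there is a unit vector $v_0$ which satisfies (\ref{question}) and
\begin{equation}\label{folner}
\lim_{r\to\infty}\frac{\mc M_{v,w}(r+r')-\mc M_{v,w}(r-r')}{\mc M_{v_0,v_0}(r)}=0\qquad(\forall\ v,w,\ \ \forall\ r'>0).
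\end{equation}
\end{itemize}

Proof of Theorem \ref{schur}: Take any unit vector $v_0$. The Main Theorem gives (\ref{question}), and shows that ${\bf d}=d$. Fix $r'$. The square root of the numerator in (\ref{folner}) is a seminorm in each of $v$ and $w$. It is $o(r^{d/2})$ for $K$-finite vectors. By the Main Theorem, it is at most $Cr^{d/2}\|v\|\|w\|$ for all vectors. By density it is $o(r^{d/2})$ for all vectors. The denominator is at least $cr^d$ for large $r$, so (\ref{folner}) holds. Thus the orthogonality relations hold, and by the Main Theorem their exponent is $d$. Q.E.D.

\subsection{A Character Formula}
Over non-archimedean fields, Kazhdan and Yom Din express the character of $\sigma$ as a limit of averages of a smooth matrix coefficient (\cite{ky}, Proposition 1.10). The uniform bound extends their formula to all local fields and all vectors.

\begin{cor}
Let $T$ be a trace class operator, for instance $T=\sigma(f)$ with $f\in C_c^\infty(G)$. For all $v,w$,
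$$\lim_{r\to\infty}\frac1{r^d}\int_{G_{<r}}\la T\sigma(g)v,\sigma(g)w\ra\,dg=\frac{\la v,w\ra}{{\bf f}(\sigma)}\,{\rm tr}\,T.$$
\end{cor}
Proof: For $T$ of rank one, this is Theorem \ref{schur}. In general, write $T=\sum_j\la\cdot,a_j\ra b_j$ with $\sum_j\|a_j\|\|b_j\|<\infty$. By the Main Theorem, the $j$-th term contributes at most $C\|v\|\|w\|\|a_j\|\|b_j\|$ for every $r\ge1$. So the limit may be taken term by term. Q.E.D.

\end{document}
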